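# Counting simple drawings and pseudo-segment graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are $2^{\Theta(n^2)}$ simple drawings of $K_n$ up to weak isomorphism, and that the same bound holds for the drawings of all $n$-vertex graphs together. We prove that there are $2^{n^{4/3+o(1)}}$ intersection graphs of $n$ pseudo-segments; the best previous upper bound had exponent $3/2$. We also solve a problem of Kynčl by showing that there are $2^{O(n^2)}$ good abstract rotation systems.

## 1. Introduction

In a *simple drawing* of a graph, any two edges share at most one point, which is a common endpoint or a proper crossing. No three edges cross at one point. Two drawings of a labelled graph are *weakly isomorphic* if the same pairs of edges cross. Let $T_{\rm w}(G)$ be the number of weak isomorphism classes of simple drawings of $G$.

A family of *pseudo-segments* is a family of simple arcs, any two of which share at most one point, which is a proper crossing.

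### Previous results

- **Complete graphs.** Pach and Tóth [9] and Kynčl (see [7]) showed that $2^{\Omega(n^2)}\le T_{\rm w}(K_n)\le 2^{O(n^2\log n)}$. Kynčl [7] improved the upper bound to $2^{n^2\alpha(n)^{O(1)}}$, where $\alpha$ is the inverse Ackermann function.
- **General graphs.** For $G$ with $n$ vertices, $m$ edges and no isolated vertices, Kynčl [7] proved $T_{\rm w}(G)\le 2^{O(n^2\log(m/n))}$, and $T_{\rm w}(G)\le 2^{O(m\sqrt n\log n)}$ when $m<n^{3/2}$.
- **Pseudo-segments.** The number of intersection graphs of $n$ pseudo-segments is $2^{o(n^2)}$ by [9], and at most $2^{O(n^{3/2}\log n)}$ by [7]. Fox, Pach and Suk [3] proved the lower bound $2^{\Omega(n^{4/3})}$. For $x$-monotone curves they proved the upper bound $2^{O(n^{4/3}\log^2 n)}$.

### New results

Let $T(n,m)$ be the sum of $T_{\rm w}(G)$ over all graphs $G$ on $\{1,\dots,n\}$ with at most $m$ edges.

**Theorem 1.** For $2\le n\le m\le n^2$,
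$$\Omega\big((nm)^{2/3}\big)\ \le\ \log T(n,m)\ \le\ O\Big(\min\big\{n\sqrt m,\ (nm)^{2/3}\log^{1/3}n\big\}\Big).$$

The upper bounds are the new part. The lower bound adapts the construction of [3].

After a perturbation removing triple points, $n$ pseudo-segments form a simple drawing of a matching. With the lower bounds quoted above, we obtain the following.

**Corollary 2.**

1. $T_{\rm w}(K_n)=2^{\Theta(n^2)}$, and $T_{\rm w}(G)\le 2^{O(n^2)}$ for every $n$-vertex graph $G$.
2. The number of intersection graphs of $n$ pseudo-segments is at most $2^{O(n^{4/3}\log^{1/3}n)}$, and hence is $2^{n^{4/3+o(1)}}$.

Part 2 also improves the $x$-monotone bound. We do not know whether the factor $\log^{1/3}n$ is necessary.

A *pre-rotation system*, or abstract rotation system, on a set $V$ assigns to each $v\in V$ a cyclic order of $V\setminus\{v\}$. It is *good* if its restriction to any four elements is the rotation system of a simple drawing of $K_4$. Kynčl bounded the number of good systems by $2^{n^2\alpha(n)^{O(1)}}$ and asked whether it is $2^{O(n^2)}$ [7, Problem 1].

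**Theorem 3.** A good pre-rotation system on $n$ elements has at most $2^{O(n)}$ good extensions by one new element. Consequently there are $2^{\Theta(n^2)}$ good pre-rotation systems on $n$ elements.

Good systems need not be drawable, so this does not follow from Theorem 1.

### Method

Bergold, Felsner, Reddy and Scheucher [1] study plane substructures by treating a drawing as a solution of a Boolean formula whose clauses forbid small obstructions, and by describing edges relative to a fixed plane star. We use such a star for Theorem 3, which bounds the number of solutions of their formula and needs only the clauses that forbid their obstruction $\Pi_4^{\rm o}$.

A general graph has no spanning star, and its rotation system does not determine its crossings. For Theorem 1 we replace the star by a triangulation, refining the topological spanning trees of [7]. Each edge has a route, and we forbid pairs of routes that must cross twice. We count the admissible sets of routes by branching, in the spirit of the container method of Kleitman and Winston [6].

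The two-stage search for double crossings is inspired by Przytycki's bound for arcs crossing at most once [10]. The logarithm gained in each stage parallels the crossing inequalities of [5].

Logarithms are natural and implied constants are absolute. Curves may be taken to be piecewise linear.

## 2. Containers in forests

An *$M$-forest* is a finite rooted forest with at most $M$ roots and the following structure.

- Each node $u$ has at most one left child $uL$, at most one right child $uR$, and no other children.
- The non-leaf nodes are partitioned into at most $M$ *classes*.
- Each class is an antichain (no member is an ancestor of another) and carries a linear order $\prec$.

A node is *below* $u$ if it is $u$ or a descendant of $u$.

A *switch* between two leaves is a pair $u\prec v$ in one class such that one leaf is below $uR$ and the other is below $vL$. Two leaves *conflict* if there are two different switches between them. A set of leaves is *admissible* if no two of its members conflict.

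**Theorem 4.** There is a constant $s_0\ge1$ with the following property. For every $M$-forest and every $s\ge s_0$, there is a family of at most $\exp(O(M^2/s))$ sets of leaves, called containers, such that each container has size at most $e^sM^2$ and every admissible set lies in a container.

The first lemma finds a class in which a large amount of weight branches.

**Lemma 5.** There is a constant $c>0$ with the following property. Let $S$ be an antichain with weights $w:S\to(0,D]$ of total $W$, and let $e^2D\le\tau\le W/M$. Write $W(u)$ for the weight of the elements of $S$ below $u$, with $W(u)=0$ if $u$ does not exist.

Then there are an integer $j\ge0$, a side $\sigma\in\{L,R\}$, a subset $S'$ of one class, and weights $w':S'\to(0,2^{-j}\tau]$ such that
$$W(uL),\,W(uR)\ge w'(u),\qquad W(u\sigma)\ge 2^jw'(u)\qquad(u\in S'),\tag{1}$$
$$w'(S')\ge c\,2^{-j/3}\,\frac WM\log\frac\tau D .\tag{2}$$

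*Proof.* Put $f(x)=x\log\min(x,\tau)$ and $f(0)=0$. For each proper ancestor $u$ of an element of $S$, let $a=W(uL)$, $b=W(uR)$, and
$$\Delta(u)=f(a+b)-f(a)-f(b).$$
Since $S$ is an antichain, $W(u)=a+b$, so the sum of the $\Delta(u)$ telescopes. Using $f(x)\ge x\log\tau-\tau$ at the roots, we get
$$
\begin{aligned}
E:=\sum_u\Delta(u)&=\sum_{r\text{ root}}f(W(r))-\sum_{x\in S}f(w(x))\\
&\ge W\log\frac{\tau}{D}-M\tau\ \ge\ \frac W2\log\frac\tau D .
\end{aligned}
$$

If $ab=0$, then $\Delta(u)=0$. Otherwise put $a'=\min(a,\tau)$ and $b'=\min(b,\tau)$, so that
$$\Delta(u)=a\log\frac{\min(a+b,\tau)}{a'}+b\log\frac{\min(a+b,\tau)}{b'}.$$
The first term vanishes if $a\ge\tau$, and is otherwise at most $a'\log(1+b'/a')$. The second term is symmetric. Let $p\le q$ be the numbers $a',b'$, and let $j=\lfloor\log_2(q/p)\rfloor$. Then
$$\Delta(u)\le p\log(1+q/p)+p\le3(j+1)p .$$
Set $w'(u)=p$, and let $\sigma$ be the side of a heavier child. Then (1) holds, and $w'(u)\le2^{-j}\tau$.

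Group the nodes with $ab>0$ by class, $\sigma$ and $j$. For each $j$ there are at most $2M$ groups. If every group had $w'$-weight less than $E/(12M(j+1)^3)$, we would get
$$E\le\frac E2\sum_{j\ge0}(j+1)^{-2}<E.$$
So some group $S'$ has at least this weight. Since $(j+1)^3=O(2^{j/3})$, this gives (2). ∎

For $a,b>0$ define
$$\Phi(a,b)=\max\{a^{2/3}b^{1/3},\,a^{1/3}b^{2/3}\}.$$
This function is symmetric, increasing, and homogeneous of degree one. Multiplying either argument by $\lambda\ge1$ multiplies $\Phi$ by at least $\lambda^{1/3}$.

**Lemma 6.** There are constants $c_1>0$ and $K_0\ge e$ with the following property. Every set $C$ of $KM^2$ leaves, with $K\ge K_0$, has nonempty subsets $A,B$ such that every leaf of $A$ conflicts with every leaf of $B$, and
$$\Phi(|A|,|B|)\ge c_1K\log^2K.$$

*Proof.* Put $\ell=\log\sqrt K$. Choose $K_0$ so that $\ell\ge2$ and $c\ell\ge3$.

Apply Lemma 5 to $C$ with unit weights, $D=1$ and $\tau=\sqrt K$. We obtain an integer $j$ and a subset $S_1$ of one class, with weights $w_1\le D_1:=2^{-j}\sqrt K$. They satisfy
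$$\tau_1:=w_1(S_1)/M\ \ge\ c\,2^{-j/3}K\ell\ \ge\ \sqrt K\,D_1.\tag{3}$$

Now apply Lemma 5 to the antichain $S_1$, with weights $w_1$ and parameters $D_1,\tau_1$. We obtain an integer $i$ and a subset $S_2$ of one class, with weights $w_2\le2^{-i}\tau_1$ of total
$$W_2\ge c\,2^{-i/3}\tau_1\ell .$$

*The first switch.* Each weight $w_2(u)$ is at most $W_2/3$. Hence $S_2$ splits into a $\prec$-initial part $U$ and a $\prec$-final part $V$, each of weight at least $W_2/3$.

Let $Q$ consist of the nodes of $S_1$ below some $uR$ with $u\in U$. Let $Q'$ consist of those below some $vL$ with $v\in V$. All the subtrees involved are disjoint, since $S_2$ is an antichain. By (1), both $w_1(Q)$ and $w_1(Q')$ are at least $W_2/3$, and one of them is at least $2^iW_2/3$. Therefore
$$\Phi(w_1(Q),w_1(Q'))\ge c\tau_1\ell/3 .\tag{4}$$

*The second switch.* Scan $S_1$ in increasing order until at least half the weight of one of $Q,Q'$ has been seen. Let $X$ be the scanned part of that set, and $Y$ the unscanned part of the other. Each keeps at least half the weight of its set, and $x\prec y$ for all $x\in X$, $y\in Y$.

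Let $A$ consist of the leaves of $C$ below some $xR$ with $x\in X$. Let $B$ consist of those below some $yL$ with $y\in Y$.

A leaf of $A$ and a leaf of $B$ have a switch $(x,y)\in X\times Y$. They also have a switch in $U\times V$, formed by proper ancestors of $x$ and $y$. These switches differ because $S_1$ is an antichain. So the two leaves conflict.

Finally, (1) for the first application gives $|A|\ge w_1(X)$ and $|B|\ge w_1(Y)$, with an extra factor $2^j$ in one of the two inequalities. By (4) and (3),
$$\Phi(|A|,|B|)\ge2^{j/3}c\tau_1\ell/6\ge c^2K\ell^2/6 .\qquad∎$$

*Proof of Theorem 4.* We first check that
$$e^{-2a/\Phi(a,b)}+e^{-2b/\Phi(a,b)}\le1 .\tag{5}$$
We may assume $a\le b$ and $\Phi(a,b)=1$, so that $b\ge1$ and $a=b^{-2}\le 1$. Then
$$e^{-2b}\le e^{-2}b^{-2}\le(1-e^{-2})a\le1-e^{-2a},$$
where the last step uses concavity.

Let $s_0=\log K_0$. Define
$$K(x)=\max(x/M^2,e^s),\qquad \theta(x)=c_1K(x)\log^2K(x),\qquad P(N)=\int_0^N\frac{2\,dx}{\theta(x)} .$$
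The function $\theta$ is nondecreasing, and
$$P(\infty)=\frac{2M^2}{c_1}\Big(\frac1{s^2}+\frac1s\Big)=O(M^2/s).$$

We show by induction on $N$ that the admissible subsets of any set $C$ of $N$ leaves are covered by at most $e^{P(N)}$ containers. If $N\le e^sM^2$, take $C$ itself.

Otherwise take $A,B$ from Lemma 6, of sizes $a,b$. Then $\Phi(a,b)\ge\theta(N)$. Every admissible subset of $C$ lies in $C\setminus A$ or in $C\setminus B$. By induction and (5), the number of containers needed is at most
$$e^{P(N-a)}+e^{P(N-b)}\le e^{P(N)}\big(e^{-2a/\theta(N)}+e^{-2b/\theta(N)}\big)\le e^{P(N)} .\qquad∎$$

## 3. From curves to forests

Let $\Sigma$ be an oriented sphere from which $n\ge1$ open discs with disjoint closures, the *holes*, have been removed. An *arc system* is a finite family of simple arcs in $\Sigma$ such that:

- each arc meets $\partial\Sigma$ exactly in its endpoints, and all endpoints are distinct;
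- any two arcs share at most one point, which is a proper crossing;
- no three arcs share a point.

A simple drawing becomes an arc system when we remove a small disc around each vertex.

A *triangulation* of $\Sigma$ is a decomposition into triangles glued along edges; it need not be simplicial. Write $\Sigma^\circ$ for $\Sigma$ with the vertices of the triangulation removed.

**Lemma 7.** Every arc system with $n$ holes admits a triangulation with $O(n)$ triangles, whose vertices avoid the arcs, with the following property. Each arc is homotopic in $\Sigma^\circ$, with fixed endpoints, to a path that meets every edge of the triangulation at most $10$ times.

*Proof.* We repeatedly cut $\Sigma$ along *thin* paths. These are simple paths in general position that cross each arc at most three times.

Let $P$ be a connected piece at some stage. The arcs induce *chords* in $P$, which divide it into *faces*. Say that a face *reaches* $J\subseteq\partial P$ if some path in $P$ from the face to $J$ crosses each arc at most once. We use two facts.

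- Every face reaches $\partial P$. If it does not meet $\partial P$, run alongside an adjacent chord to the end of that chord.
- Suppose two faces, possibly equal, have intersecting closures and reach disjoint sets $J,J'$. Then a thin path joins $J$ to $J'$. Indeed, we can pass between the two faces near a common boundary point, crossing each arc at most once. Concatenate the three paths and erase loops.

*Step 1: cutting to a disc.* Mark three points on each component of $\partial\Sigma$, dividing it into three *sides*.

Suppose $P$ has several boundary components. Every face reaches some component, and every component is reached. Since $P$ is connected, two faces with intersecting closures reach different components. Cut along a thin path joining these components. This keeps $P$ connected, reduces the number of boundary components by one, and adds four sides.

After $n-1$ cuts we have a disc with at most $7n$ sides. Each side is part of $\partial\Sigma$ or part of one cut.

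*Step 2: cutting to small discs.* Suppose a disc has $k\ge8$ sides. Divide its boundary into four consecutive blocks $J_1,\dots,J_4$, each of at least two sides. Let $F_i$ be the union of the closures of the faces that reach $J_i$. These closed sets cover the disc, and $J_i\subseteq F_i$.

Identify the disc with a square with sides $J_1,\dots,J_4$. For $i=1,2$, the continuous function
$$\operatorname{dist}(x,F_i)-\operatorname{dist}(x,F_{i+2})$$
is nonpositive on $J_i$ and nonnegative on $J_{i+2}$. By the Poincaré–Miranda theorem, the two functions have a common zero. This point lies in some $F_i$, and hence also in the opposite set. So a thin path joins two opposite blocks.

Cutting along it gives discs with $k_1,k_2\ge5$ sides, where
$$(k_1-4)+(k_2-4)=k-4.$$
Thus the process stops after $O(n)$ cuts, and then every disc has at most seven sides. An arc meets each side at most three times, so it has at most $10$ chords in each disc.

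*Step 3: triangulating.* The cuts and $\partial\Sigma$ form a plane graph with $O(n)$ vertices and edges. Triangulate each disc by diagonals, using all vertices of this graph on its boundary. This gives $O(n)$ triangles. Within its disc, each chord is homotopic to a path that crosses each diagonal at most once. The lemma follows. ∎

Fix such a triangulation and orient each arc. A *gate* is an edge of the triangulation together with a direction of crossing.

The universal cover of $\Sigma^\circ$ consists of triangles glued in the pattern of a tree. A lift of an arc joins two boundary edges of the cover. If these coincide, call the arc *trivial*; its *route* is the corresponding boundary edge of $\Sigma$. Otherwise there is a unique non-backtracking sequence of gates from the first edge to the second. Its projection to $\Sigma$ is the *route* of the arc.

A nontrivial route starts with an inward boundary gate and ends with an outward one. By Lemma 7 it uses each gate at most $10$ times. Call every non-backtracking gate sequence with these properties a *possible route*.

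The nonempty prefixes of possible routes form a forest, whose leaves are the possible routes. The last gate of a non-leaf node $u$ enters a triangle. The children $uL$ and $uR$, where they exist, leave this triangle through its left and right edge.

Put two non-leaf nodes in the same class if they have the same last gate $g$ and contain $g$ equally often. Each class is an antichain. To order a class, lift its members so that they end at the same lift $\tilde g$ of $g$. They then start at distinct boundary edges behind $\tilde g$. Order them as these edges occur along the boundary, from the left end of $\tilde g$ to its right end.

This defines an $M$-forest with $M=\Theta(n)$, which depends only on the combinatorial triangulation. Part 1 of the next lemma is a form of the classical linking criterion for curves on surfaces; compare [2].

**Lemma 8.**

1. The routes of the nontrivial arcs form an admissible set.
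2. Whether two arcs cross is determined by the combinatorial triangulation, their routes, and the order of their endpoints along the boundary edges. The order is not needed if no boundary edge contains endpoints of both arcs.

*Proof.* (1) Let $a,b$ be two arcs, and fix a lift $\tilde a$. Consider a switch $u\prec v$ between their routes. It specifies one occurrence of the same gate on each route. It therefore specifies a lift $\tilde b$ whose route shares the corresponding lifted gate $\tilde g$ with the route of $\tilde a$.

The triangles met by the two lifts form a polygon. Traverse its boundary from the left end of $\tilde g$, going first behind $\tilde g$. We meet, in this order:

- the start of the route through $u$;
- the start of the route through $v$;
- the end of the route through $uR$;
- the end of the route through $vL$.

The endpoints alternate, so $\tilde a$ and $\tilde b$ intersect.

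The two lifted routes separate immediately after $\tilde g$. Since they are paths in a tree, $\tilde g$ is their last common gate. Hence $\tilde b$ determines the switch, and different switches give different lifts of $b$.

Distinct lifts of the simple arc $b$ are disjoint, and $\tilde a$ projects injectively. Two switches would therefore give two common points of $a$ and $b$, which is impossible.

(2) The route and the endpoints determine an arc up to homotopy with fixed endpoints. For arcs with distinct endpoints on the boundary, the parity of the number of crossings is invariant under such homotopies. It is also invariant under sliding endpoints along boundary edges, provided no endpoint passes an endpoint of the other arc. Since the number of crossings is $0$ or $1$, its parity determines it. ∎

For $n\ge2$ there are $2^{O(n\log n)}$ combinatorial triangulations with $O(n)$ triangles and labelled holes. For each of them and each $s$, fix a family of containers as in Theorem 4.

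**Proposition 9.** Let $n\ge2$ and $s\ge s_0$. The crossing pairs of an arc system with at most $n$ holes and $m$ labelled arcs can be specified using
$$O\big(n^2/s+ms+(n+m)\log(n+m)\big)$$
bits.

*Proof.* Specify the triangulation and a container for the nontrivial routes. Specify each route, as a member of the container or as a boundary edge. Specify the order of the endpoints. Apply Lemma 8. ∎

## 4. Proof of Theorem 1

### The bound $O(n\sqrt m)$

In a simple drawing, every edge joins two different holes, so its route is nontrivial and identifies its endvertices. Adjacent edges do not cross. By Lemma 8, the triangulation and the unordered set of routes therefore determine the graph and its crossing pairs.

Take $s=s_0n/\sqrt m$. A container has $O(e^sn^2)$ members, so it has at most $\big(O(e^sn^2/m)\big)^m$ subsets of size at most $m$. Hence
$$\log T(n,m)=O\Big(n\log n+\frac{n^2}{s}+ms+m\log\frac{n^2}{m}\Big)=O(n\sqrt m).$$

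### The bound $O((nm)^{2/3}\log^{1/3}n)$

We use Miller's separator theorem [8] in the following form. A maximal plane graph with $N\ge3$ vertices and nonnegative vertex weights has a simple cycle of length $O(\sqrt N)$ with at most two thirds of the total weight strictly on each side.

For an arc system, let $\nu$ be the number of holes minus two, and let $X$ be the number of crossings.

**Lemma 10.** An arc system with $\nu\ge4$ can be replaced by two systems of subarcs such that:

- every crossing occurs in exactly one of them;
- their parameters satisfy $\nu_1+\nu_2=\nu$ and $\nu_1,\nu_2\le3\nu/4$;
- the total number of arcs increases by at most $O(\sqrt{\nu+X})$.

*Proof.* Discard all uncrossed arcs. Contract the holes to vertices and place a vertex at each crossing. The resulting plane multigraph has at most $4X$ edges. Subdivide each edge twice and complete the result to a maximal plane graph. It has $O(\nu+X)$ vertices.

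Apply Miller's theorem with weight one on each hole and zero elsewhere. Perturb the cycle so that it avoids the vertices other than holes and is transverse to the arcs, and then restore the holes. We obtain a simple closed curve $\gamma$ that crosses the arcs $O(\sqrt{\nu+X})$ times. It passes through each hole at most once, and at most $2(\nu+2)/3$ holes lie entirely on either side.

For each side of $\gamma$, form an arc system from the subarcs on that side. Its holes are the old holes lying entirely on that side, together with one new hole. The new hole is the union of the other side and the holes traversed by $\gamma$, which is a disc.

Each system has at most $2(\nu+2)/3+1$ holes, and together they have at most $\nu+4$. Add small holes away from the arcs until the total is $\nu+4$, respecting the individual bounds. Then $\nu_1+\nu_2=\nu$ and $\nu_i\le(2\nu+1)/3\le3\nu/4$. ∎

Let $4\le r\le n$. Start with the arc system of the drawing, and apply Lemma 10 to every system with $\nu>r$, as in Frederickson's $r$-divisions [4]. Each system produced has $\nu>r/4$. So there are $O(n/r)$ final systems, each with at most $r+2$ holes.

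To count the arcs, fix $k\ge0$ and consider the systems in the recursion with
$$(4/3)^kr<\nu\le(4/3)^{k+1}r.$$
None of them descends from another. There are thus at most $(3/4)^kn/r$ of them, and their values of $\nu+X$ sum to at most $n+m^2\le2m^2$. By Cauchy–Schwarz, splitting them adds $O((3/4)^{k/2}m\sqrt{n/r})$ arcs. Summing over $k$, the final systems have $O(m\sqrt{n/r})$ arcs in total.

To specify the drawing up to weak isomorphism, list its edges and record, for each final arc, the edge that contains it. Then encode each final system by Proposition 9 with $s=s_0+\log n$. The total number of bits is
$$O\Big(\frac{nr}{\log n}+n\log n+m\sqrt{\frac nr}\,\log n\Big).$$

We may assume that $n$ is large. If $m\le n^2/\log^2n$, take $r=(m^2\log^4n/n)^{1/3}$. This lies in $[4,n]$ and gives $O((nm)^{2/3}\log^{1/3}n)$ bits. If $m>n^2/\log^2n$, then $n\sqrt m\le(nm)^{2/3}\log^{1/3}n$, and the first bound suffices.

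### The lower bound

We follow the incidence construction of [3], allowing edges to share endpoints. For large $n$, put
$$k=\lceil(n^2/m)^{1/3}\rceil,\qquad q=\lfloor n/(10k^2)\rfloor.$$
Draw the segments $y=ax+b$, $0\le x\le k+1$, for integers $1\le a\le q$ and $1\le b\le kq$. For each integer point $(x,y)\in[1,k]\times[1,2kq]$, add a vertical edge from $(x,y)$ to $(x,y+\frac12)$. This uses at most $8k^2q\le n$ vertices and $kq^2+2k^2q\le m$ edges.

Bend each nonvertical segment at $x=1,\dots,k$, moving each bend up or down by a tiny generic amount. Parallel segments stay disjoint. For two segments of different slopes, the height difference stays strictly monotone. So the drawing is simple.

A bend crosses the corresponding vertical edge exactly when it was moved up. This gives $2^{k^2q^2}=2^{\Omega((nm)^{2/3})}$ weak isomorphism classes, and completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 3

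We use the *parity condition* [7, Section 3.5]: on four elements, reversing exactly one of the four rotations turns a drawable system into a non-drawable one, and conversely.

### Reduction to a Boolean matrix

Fix a good system on $U\cup\{z\}$, with $z$ as star vertex, and let $v$ be the new element. Fix the position of $v$ in the rotation of $z$; there are at most $n$ choices. Cut every other rotation at $z$ to obtain a linear order.

For a good extension, let $<$ be the order of $U$ at $v$. For distinct $x,y\in U$, put $b_{xy}=1$ if $y$ precedes $v$ in the order at $x$, and $b_{xy}=0$ otherwise. The parity condition on $\{z,v,x,y\}$ reads
$$[x<y]\equiv b_{xy}+b_{yx}+c_{xy}\pmod 2,\tag{6}$$
where $c_{xy}$ does not depend on the extension. Thus the matrix $b$ determines the extension. Its principal submatrix on $S\subseteq U$ determines $<$ on $S$.

In the fixed order at $x$, row $x$ of any principal submatrix has the form $1\cdots10\cdots0$. Call its last $1$ and its first $0$ *loose*. The other entries of the row determine whether a given entry is loose. If it is not loose, they also determine its value.

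Choose an extension uniformly at random, and let $Z_S$ be its principal submatrix on $S$. Let $h_k$ be the average of the entropy $H(Z_S)$ over all $k$-sets $S\subseteq U$. Put $g_k=h_k-h_{k-1}$. Then $g_1=0$, and $g_k$ is the average of $H(Z_S\mid Z_{S-x})$. It suffices to show that $g_k=O(1)$, since then $H(Z_U)=O(n)$.

For $k\ge2$, let $I_k$ be the average of the conditional mutual information
$$I(Z_{S-x};Z_{S-y}\mid Z_{S-x-y})$$
over all $k$-sets $S$ and distinct $x,y\in S$. By the chain rule, $g_k-g_{k-1}+I_k$ is the average of $H(Z_S\mid Z_{S-x},Z_{S-y})$.

Given $Z_{S-x}$ and $Z_{S-y}$, only $b_{xy}$ and $b_{yx}$ are missing, and each is determined unless it is loose. A row has at most two loose entries among its $k-1$ entries. Hence
$$g_k-g_{k-1}\le\frac{4\log2}{k-1}-I_k .\tag{7}$$
We now show that $I_k$ is large whenever $g_k$ is large.

### Resampling

Fix a $k$-set $S$ and sample $Z=Z_S$. Given $Z$, independently for each $x\in S$, sample $Z^x$ from the conditional distribution of $Z_S$ given $Z_{S-x}$. Then
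$$H\big((Z^x)_{x\in S}\mid Z\big)=\sum_{x\in S}H(Z_S\mid Z_{S-x}).$$

Identify $S$ with $\{1,\dots,k\}$ using the order determined by $Z$. The order determined by $Z^x$ is obtained by moving $x$ to a half-integer $x^*\in\{\frac12,\dots,k+\frac12\}$. If the order is unchanged, take $x^*=x+\frac12$.

Say that $x,y$ *interleave* if $x,x^*,y,y^*$ are distinct and exactly one of $y,y^*$ lies between $x$ and $x^*$. This relation is symmetric. Let $Y$ be the number of interleaving pairs.

**Claim A.** $H((Z^x)_x\mid Z)\le\mathbb EY+O(k)$.

*Proof.* We give a prefix-free code of length at most $Y+O(k)$ bits.

Specify the set of elements that move right, and the multiset of their targets, using $O(k)$ bits. Process these elements in increasing order of target, breaking ties by decreasing order of $x$. To identify the next element $x$, write in unary the number of unprocessed right-moving elements $y$ with $x<y<x^*$. Each such $y$ has $y^*>x^*$, so it interleaves with $x$. Treat the left-moving elements symmetrically. This specifies all $x^*$ in $Y+O(k)$ bits.

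Column $x$ of $Z^x$ can differ from column $x$ of $Z$ only in entries that are loose in $Z$. So $2k$ further bits specify these columns for all $x$. Equation (6) then determines row $x$ of $Z^x$. ∎

Call a pair $\{x,y\}$ *impossible* if no value of $Z_S$ agrees both with $Z^x$ on $S-y$ and with $Z^y$ on $S-x$.

**Claim B.** All but at most $5k$ interleaving pairs are impossible.

*Proof.* Discard the pairs with $|x-y|=1$. Also discard those for which entry $xy$ is loose in $Z$ or $Z^x$, or entry $yx$ is loose in $Z$ or $Z^y$. At most $5k$ pairs are discarded.

Let $x,y$ be a remaining interleaving pair, and suppose a value $\widehat Z$ has both required restrictions. Interleaving implies $|x-x^*|>\frac12$, $|y-y^*|>\frac12$ and $x^*\ne y^*$. Since also $|x-y|>1$, some element of $S\setminus\{x,y\}$ lies between $x^*$ and $y^*$. Thus $x$ precedes $y$ in $\widehat Z$ exactly when $x^*<y^*$.

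The conditions on loose entries give
$$\widehat Z_{xy}=Z^x_{xy},\quad \widehat Z_{yx}=Z^y_{yx},\quad Z^y_{xy}=Z_{xy},\quad Z^x_{yx}=Z_{yx}.$$
Adding (6) for the four matrices $Z,Z^x,Z^y,\widehat Z$ therefore yields
$$[x<y]+[x^*<y]+[x<y^*]+[x^*<y^*]\equiv0\pmod 2.$$
For an interleaving pair this sum is odd, a contradiction. ∎

**Claim C.** $\Pr[\{x,y\}\text{ is impossible}]\le e\cdot I(Z_{S-x};Z_{S-y}\mid Z_{S-x-y})$.

*Proof.* Condition on a value of $Z_{S-x-y}$. Put $A=Z_{S-y}$, $B=Z_{S-x}$ and $I=I(A;B)$. Let $A'$ be the restriction of $Z^x$ to $S-y$, and $B'$ the restriction of $Z^y$ to $S-x$.

Both $(A',B)$ and $(A,B')$ have the law of $(A,B)$. Moreover, $A'$ and $B'$ are independent given $B$. By data processing, $I(A';B')\le I$.

Let $\mu$ be the product of the laws of $A$ and $B$. Let $F$ be the complement of the support of $(A,B)$. Then
$$I\ge-\log(1-\mu(F))\ge\mu(F).$$
Apply the standard inequality $\mathbb E_\rho f\le D_{\rm KL}(\rho\|\mu)+\log\mathbb E_\mu e^f$ to the law $\rho$ of $(A',B')$ and to $f=\mathbf 1_F$. It gives
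$$\Pr[(A',B')\in F]\le I+\log\big(1+(e-1)\mu(F)\big)\le eI .$$
Now average over the conditioning. ∎

### Conclusion

Combining the three claims and averaging over $S$, we find a constant $C>0$ with
$$kg_k\le Ck+e\binom k2I_k .$$
Substituting in (7),
$$g_k-g_{k-1}\le\frac{4\log2-\frac2e(g_k-C)}{k-1}.$$
The right side is negative when $g_k>C+5$. Since $g_1=0$, induction gives $g_k\le C+5$ for all $k$.

So there are at most $2^{O(n)}$ good extensions. Adding the elements one at a time gives at most $2^{O(n^2)}$ good systems. The matching lower bound follows from $T_{\rm w}(K_n)\ge2^{\Omega(n^2)}$, since the rotation system of a simple drawing of $K_n$ determines its crossing pairs [9]. ∎
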